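\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\id}{{\rm id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{A splitting lemma for the Douglas functional and the Morse
inequalities for minimal discs in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Morse inequalities for minimal discs spanning a generic Jordan curve
are known in $\R^n$ for $n\ge4$. In $\R^3$ branched discs survive
perturbation of the curve and are always degenerate, and the known generic
result is Tromba's formula for the Euler characteristic. We prove the full
inequalities in $\R^3$: a disc of index $i$ with $b$ branch points counts as
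$2^b$ critical points of index $i+b$. The main tool is a splitting lemma for
the Douglas functional in the uniform topology, in which this functional is
not even continuous. It combines convexity on a subspace of finite
codimension, valid on a whole uniform neighborhood, with the implicit
function theorem in a stronger norm.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A Jordan curve $\Gamma$ may bound many minimal discs, and Morse theory
should relate their numbers. This program was started in 1939 by
Morse--Tompkins \cite{MT} and Shiffman \cite{Sh}; see \cite{BMS} for a
modern account and a correction. Their relations involve type numbers
defined by sublevel sets in the uniform topology, and do not say how these
numbers are read off from a given surface.

Struwe \cite{St1,St2} proved Morse inequalities in terms of the index of the
Hessian, for curves that bound only nondegenerate discs. Jost and Struwe
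\cite{JS} extended the theory to other topological types. By the index
theorem of B\"ohme and Tromba \cite{BT}, nondegeneracy is a generic property
of curves in $\R^n$ if $n\ge4$.

It is not generic in $\R^3$. There a simple interior branch point cannot in
general be removed by perturbing $\Gamma$, and it forces two null directions
of the Hessian \cite{BT}. The theorems that exclude branch points, from
Osserman \cite{Os} to the recent boundary theorem of Gao \cite{Ga}, concern
minimizers and do not apply to the other discs. Tromba \cite{Tr1,Tr2}
developed a degree theory in which a generic disc with $b$ branch points has
local degree $\pm2^b$, and proved that these degrees add up to $1$; see also
\cite{DHT2}. To our knowledge the Morse \emph{inequalities} for generic
curves in $\R^3$ have remained open. We prove that for such a curve
\begin{equation}\label{e:1.1}
\sum_X 2^{\,b(X)}\,t^{\,i(X)+b(X)}=1+(1+t)Q(t).
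\end{equation}
Here $X$ runs over the minimal discs, $i(X)$ is the Morse index of area,
$b(X)$ is the number of branch points, and $Q$ is a polynomial with
nonnegative integer coefficients. The value $t=-1$ gives Tromba's equality.

\subsection{Notation and terminology}

Let $\D$ be the unit disc, $z=re^{i\theta}$, and let $\Gamma\subset\R^3$ be
parametrized by a $2\pi$-periodic embedding $\gamma$ of class at least
$C^1$, with $\gamma'\neq0$. We write $H^k$ for Sobolev spaces of periodic
functions, $\|\cdot\|$ for the norm of $L^2(0,2\pi)$, and $\mathsf h[f]$ for
the harmonic extension of $f$. The dot product is extended bilinearly to
$\C^3$.

Let $\mathcal P$ be the space of continuous nondecreasing $u:\R\to\R$ with
$u(\theta+2\pi)=u(\theta)+2\pi$, with the uniform topology. The
\emph{Douglas functional} is
$$
E(u)=\frac12\int_\D|\nabla\mathsf h[\gamma\circ u]|^2\in[0,\infty].
$$
If $E(u)<\infty$ and $X=\mathsf h[\gamma\circ u]$ satisfies
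$X_z\cdot X_z=0$, then $X$ is a \emph{minimal disc}. The zeros of $X_z$ in
$\overline\D$ are its \emph{branch points}.

We identify $u$ with its generalized inverse $v$. This is a strictly
increasing function, possibly with jumps, and $v(s+2\pi)=v(s)+2\pi$.
\emph{Convexity always refers to the variable $v$.} Convergence in
$\mathcal P$ is the same as convergence of $v$ in $L^2(0,2\pi)$, since
monotone functions that converge in measure to a continuous limit converge
uniformly.

The group $\mathcal G$ of lifts to $\R$ of the M\"obius transformations of
$\partial\D$ acts by $v\mapsto\phi\circ v$ and preserves $E$. Its Lie algebra
is $\mathfrak m={\rm span}\{1,\cos\theta,\sin\theta\}$. Fix smooth
probability densities $\rho_1,\rho_2,\rho_3$, positive exactly on three open
intervals $I_1<I_2<I_3$ with disjoint closures in $(0,2\pi)$, and put
$$
\M=\Bigl\{v\in\mathcal P:\ \int_0^{2\pi}\rho_j(s)(v(s)-s)\,ds=0,\ j=1,2,3\Bigr\}.
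$$
By Lemma~\ref{lem:A.1}, $\M$ is a copy of $\mathcal P/\mathcal G$. Minimal
discs are counted as points of $\M$. With $E^a=\{v\in\M:E(v)\le a\}$, the
\emph{critical groups} of a minimal disc are the integral singular homology
groups
$$
C_k(X)=H_k(E^a,E^a\setminus\{X\}),\qquad a=E(X).
$$
The groups $C_k(f,x)$ of any other function $f$ are defined in the same way.

We use the following classical facts \cite{DHS,DHT1}. Every minimal disc
satisfies $E(X)\le{\rm length}(\Gamma)^2/4\pi$. If $\Gamma$ is of class
$C^6$, every minimal disc is of class $C^5(\overline\D)$, and a uniformly
convergent sequence of minimal discs spanning $\Gamma$ converges in
$C^2(\overline\D)$.

Suppose that $\Gamma$ is $C^6$ and $X$ has no boundary branch point. Let
$b(X)$ be the total order of its branch points. The unit normal $N$ extends
smoothly over them. We denote by $i(X)$ and $\nu(X)$ the index and the
nullity of the second variation of area,
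$$
\mathcal J(f)=\int_\D|\nabla f|^2-|\nabla N|^2f^2,\qquad f\in H^1_0(\D).
$$

\subsection{Method and overview}

The method comes from Lu's splitting lemma for nonsmooth functionals
\cite{Lu}, which builds on the Morse--Palais lemma of Duc, Hung and Khai
\cite{DHK}. Lu's idea is that the Hessian need not be continuous in the
topology where Morse theory is done. It suffices that it stay positive, on a
subspace of finite codimension, throughout a neighborhood in that topology.
The reduction to finitely many variables can be carried out in a stronger
norm, and convexity transfers the result to the weaker one.

The theorem of \cite{Lu} does not apply as it stands, because $E$ is only
lower semicontinuous and lives on a convex set without interior. We recover
the required positivity in the variable $v$. There $E$ is an integral with a
logarithmic kernel, a form that goes back to Douglas \cite{Do} (see
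\cite{GM}), and the singular part of the integral is convex. This is the
displacement convexity of McCann \cite{Mc}. For the global theory we use the
Moreau envelope \cite{Mo}, in the manner of Ekeland and Lasry \cite{EL}.

Three further ingredients are not new. The comparison of the second
variations of energy and area is classical (see \cite{DHT2,EM}), and the
formula for the third variation is Tromba's \cite{Tr2,Tr3}; we include short
proofs of both. The generic absence of boundary branch points and of
multiple branch points is quoted from \cite{BT}.

Section~\ref{sec:2} states the results. Section~\ref{sec:3} proves the
splitting lemma, and Section~\ref{sec:4} computes the critical groups.
Section~\ref{sec:5} contains the global theory, and Section~\ref{sec:6}
treats genericity. Appendix~\ref{app:A} collects the elementary properties
of $\M$ and $E$.

\section{Statements of main results}\label{sec:2}

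\begin{theorem}[Splitting]\label{th:2.1}
Let $\Gamma$ be of class $C^6$, and let $X$ be a minimal disc without
boundary branch points. There are a neighborhood $\mathcal N$ of $X$ in
$\M$, a closed ball $D\subset\R^p$ centered at $0$, a continuous map
$\Pi:\mathcal N\to D$, and a continuous section $y\mapsto v_y$ of $\Pi$ with
$v_0=X$, which have the following properties.
\begin{enumerate}
\item[\bf (a)] Each fibre $\Pi^{-1}(y)$ is convex, $E$ is convex on it, and
$v_y$ is the only minimum point of $E$ on it.
\item[\bf (b)] The function $g(y)=E(v_y)$ is of class $C^3$. The origin is a
critical point of $g$ with index $i(X)$ and nullity $\nu(X)+2b(X)$.
\item[\bf (c)] The minimal discs near $X$ are exactly the $v_y$ with
$dg(y)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Shifting]\label{cor:2.2}
In this situation $C_k(X)\cong C_k(g,0)$ for all $k$. If $X$ is isolated,
then $C_k(X)=0$ unless $i(X)\le k\le i(X)+\nu(X)+2b(X)$.
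\end{corollary}

We call a minimal disc spanning a $C^6$ curve \emph{ordinary} if it
satisfies three conditions.
\begin{enumerate}
\item[\bf (O1)] It has no boundary branch point.
\item[\bf (O2)] At each interior branch point $z_j$,
$$
X_z=A_j(z-z_j)+B_j(z-z_j)^2+\cdots
$$
with $A_j,B_j\in\C^3$ linearly independent. Equivalently, the branch point
is simple and the Gauss map is unramified there.
\item[\bf (O3)] $\nu(X)=0$.
\end{enumerate}

\begin{theorem}\label{th:2.3}
An ordinary minimal disc $X$ is isolated, and
$$
C_k(X)\cong\begin{cases}\Z^{2^{b(X)}}&\text{if }k=i(X)+b(X),\\
0&\text{otherwise.}\end{cases}
$$
\end{theorem}

The next theorem is a form of the relations of \cite{MT,Sh} for the groups
$C_k(X)$. It makes no assumption on branch points or on degeneracy.

\begin{theorem}\label{th:2.4}
Let $\Gamma$ be of class $C^1$ and bound only finitely many minimal discs.
Then each $\bigoplus_kC_k(X)$ is finitely generated, and
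$$
\sum_X\sum_k{\rm rank}\,C_k(X)\,t^k=1+(1+t)Q(t)
$$
for a polynomial $Q$ with nonnegative integer coefficients.
\end{theorem}

\begin{theorem}[Morse inequalities in $\R^3$]\label{th:2.5}
\begin{enumerate}
\item[\bf (i)] Let $r$ be a sufficiently large integer. For $\gamma$ in a
residual subset of the $H^r$ embeddings of the circle in $\R^3$, all minimal
discs are ordinary.
\item[\bf (ii)] If all minimal discs spanning a $C^6$ curve are ordinary,
they are finite in number and \eqref{e:1.1} holds. In particular the numbers
$m_k=\sum_{i(X)+b(X)=k}2^{b(X)}$ satisfy
$$
m_k-m_{k-1}+\cdots+(-1)^km_0\ge(-1)^k\qquad(k\ge0),
$$
with equality for large $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:2.6}
\begin{enumerate}
\item[\bf (i)] Let a curve as in Theorem~\ref{th:2.5}(ii) bound $n$ stable
immersed discs, $n'$ immersed discs of index one, and $n''$ stable discs
with exactly one branch point. Then $n'+2n''\ge n-1$.
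\item[\bf (ii)] If a $C^6$ curve bounds one ordinary disc that is branched
or unstable, then it bounds at least three minimal discs.
\end{enumerate}
\end{corollary}

\section{Proofs of Theorem~\ref{th:2.1} and Corollary~\ref{cor:2.2}}\label{sec:3}

Reparametrize $\Gamma$ so that $\gamma(\theta)=X(e^{i\theta})$. Then
$\gamma\in C^5$, $\gamma'\ne0$, and $X$ corresponds to $u=v=\id$. The change
of parameter does not affect the affine structure of the variable $v$. The
set $\M$ keeps its form, with three new periodic densities of class $C^4$,
again denoted by $\rho_1,\rho_2,\rho_3$.

Put $Z=X_z$, and write $Z=R\widetilde Z$, where $R$ is a monic polynomial of
degree $b=b(X)$ with zeros in $\D$ and $\widetilde Z$ has no zero in
$\overline\D$. Let $\Lambda$ be the Dirichlet-to-Neumann operator of $\D$.
For small $\psi\in H^2$ set $u=\id+\psi$, $Y=\mathsf h[\gamma\circ u]$ and
$e(\psi)=E(u)$. Then
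$$
de(\psi)\chi=\int_0^{2\pi}F(\psi)\chi\,d\theta,\qquad
F(\psi)=\Lambda(\gamma\circ u)\cdot\gamma'(u).
$$
The map $F:H^2\to H^1$ is $C^2$ near $0$, so $e$ is $C^3$. On $\partial\D$,
\begin{equation}\label{e:3.1}
u'F(\psi)=Y_r\cdot Y_\theta=-2\,{\rm Im}(z^2Y_z\cdot Y_z).
\end{equation}
Thus $F(\psi)=0$ exactly when $Y$ is a minimal disc. Let $L=dF(0)$ and
$q(\chi)=\int\chi L\chi$. Explicitly,
\begin{equation}\label{e:3.2}
L\chi=\gamma'\cdot\Lambda(\chi\gamma')+(\Lambda\gamma\cdot\gamma'')\chi
=-4\,{\rm Im}(z^2Z\cdot Z_\chi),
\end{equation}
where $Z_\chi=\partial_z\mathsf h[\chi\gamma']$. Hence $L\chi=0$ if and only
if $Z\cdot Z_\chi=0$. Since $E$ is $\mathcal G$-invariant,
$\mathfrak m\subset\ker L$.

\begin{lemma}\label{lem:3.1}
The operator $L:H^2\to H^1$ is symmetric and Fredholm of index zero, and
$q(\chi)\ge c\|\chi\|_{H^{1/2}}^2-C\|\chi\|^2$ with $c>0$. The index of $q$
is $i(X)$, and $\dim\ker L=\nu(X)+2b+3$.
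\end{lemma}

\begin{proof}
By \eqref{e:3.2}, $L-|\gamma'|^2\Lambda$ has order zero. This gives the first
sentence. It also shows that index and kernel are unchanged when $q$ is
considered on $H^{1/2}$.

\noindent{\bf Step 1}. Let $\mathcal V$ be the space of $V\in H^1(\D,\R^3)$
whose trace has the form $\chi\gamma'$, and put
$$
\mathcal Q(V)=\int_\D|\nabla V|^2+\int_0^{2\pi}(\Lambda\gamma\cdot\gamma'')\chi^2
=q(\chi)+\int_\D|\nabla(V-\mathsf h[\chi\gamma'])|^2 .
$$
So $\mathcal Q$ and $q$ have the same index and nullity. We claim that
\begin{equation}\label{e:3.3}
\mathcal Q(V)=\mathcal J(V\cdot N)
+8\int_\D|\widetilde Z\cdot V_z|^2/|\widetilde Z|^2 .
\end{equation}
Both sides are continuous on $\mathcal V$, and points have zero capacity. So
we may assume that $V$ is $C^2$ and vanishes near the branch points. Take a
variation $X_t$ with initial velocity $V$ and boundary values
$\gamma(\theta+t\chi)$, equal to $X$ near the branch points. The second
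derivative of its energy at $t=0$ is $\mathcal Q(V)$, and that of its area
is $\mathcal J(V\cdot N)$. With $\varrho=2|\partial_zX_t|^2$ and
$\Phi=\partial_zX_t\cdot\partial_zX_t$, the difference of the two integrands
is
$$
\varrho-\sqrt{\varrho^2-4|\Phi|^2}=4t^2|Z\cdot V_z|^2/|Z|^2+o(t^2).
$$
This proves \eqref{e:3.3}.

\noindent{\bf Step 2}. Write $V=fN+2\,{\rm Re}(\sigma\widetilde Z)$ with $f$
real and $\sigma$ complex. Then $V\in\mathcal V$ means that $f=0$ and
$\sigma\in izR\,\R$ on $\partial\D$. Moreover
$$
\widetilde Z\cdot V_z=f\,\widetilde Z\cdot N_z
+|\widetilde Z|^2\,\overline{\sigma_{\bar z}} .
$$
The function $zR$ has winding number $b+1\ge0$ on $\partial\D$. By the theory
of the Riemann--Hilbert problem \cite{Ve}, the map
$\sigma\mapsto\sigma_{\bar z}$ with this boundary condition is onto
$L^2(\D,\C)$, and its kernel has real dimension $2(b+1)+1$. Therefore
$V\mapsto(f,\widetilde Z\cdot V_z)$ maps $\mathcal V$ onto
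$H_0^1(\D)\times L^2(\D,\C)$ with a kernel of dimension $2b+3$. The lemma now
follows from \eqref{e:3.3}.
\end{proof}

Write $\Delta_hv(s)=v(s+h)-v(s)$, $K(s,t)=\gamma'(s)\cdot\gamma'(t)$ and
$W(a)=-\log|\sin(a/2)|$. By Lemma~\ref{lem:A.2},
\begin{equation}\label{e:3.4}
E(v)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}K(s+h,s)\,W(\Delta_hv(s))\,ds\,dh .
\end{equation}
The next lemma plays the part of the positivity condition (D4) in \cite{Lu}.

\begin{lemma}\label{lem:3.2}
For every large integer $n_0$ there is $\varepsilon>0$ with the following
property. Let $v$ and $v+\varphi$ be elements of $\mathcal P$ of finite
energy, at uniform distance at most $\varepsilon$ from $\id$. If $\varphi$
is orthogonal to all trigonometric polynomials of degree at most $n_0$, then
$t\mapsto E(v+t\varphi)-t^2\|\varphi\|^2$ is convex on $[0,1]$.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ and $\kappa>0$ such that $K(s+h,s)\ge\kappa$ for
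$|h|\le\eta$. Let $n_0\ge2\pi/\eta$ and $\varepsilon=1/n_0$, so that
$\varepsilon\le\eta/4$. We have $W''(a)=1/(4\sin^2(a/2))\ge a^{-2}$ on
$(0,2\pi)$. Consider $a=\Delta_h(v+t\varphi)(s)$ in three ranges of $h$.
\begin{itemize}
\item If $0<h<\eta$, then $0<a\le h+2\varepsilon$, so
$KW''(a)\ge\kappa(h+2\varepsilon)^{-2}$.
\item If $\eta\le h\le2\pi-\eta$, then $a\in[\eta/2,2\pi-\eta/2]$, so
$|KW''(a)|$ is bounded independently of $n_0$.
\item If $2\pi-\eta<h<2\pi$, then $KW''(a)\ge0$.
\end{itemize}
By \eqref{e:3.4}, the function $E(v+t\varphi)-\frac12t^2\Theta$ is convex,
where
$$
\Theta=\frac\kappa{2\pi}\int_0^\eta\frac{\|\Delta_h\varphi\|^2}{(h+2\varepsilon)^2}\,dh
-C_0\|\varphi\|^2
$$
and $C_0$ does not depend on $n_0$. For $|k|>n_0$,
$$
\int_0^\eta\frac{|e^{ikh}-1|^2}{(h+2\varepsilon)^2}\,dh
\ge\frac{n_0^2}{(2\pi+2)^2}\int_0^{2\pi/n_0}(2-2\cos kh)\,dh\ge\frac{n_0}7 .
$$
Parseval's identity gives $\Theta\ge(\kappa n_0/14\pi-C_0)\|\varphi\|^2$,
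which is at least $2\|\varphi\|^2$ for large $n_0$.
\end{proof}

Fix $n_0$ so large that Lemma~\ref{lem:3.2} holds and, by
Lemma~\ref{lem:3.1}, $q$ is positive definite on the functions orthogonal to
the trigonometric polynomials of degree at most $n_0$. Complete
$\rho_1,\rho_2,\rho_3$ to a basis $\rho_1,\dots,\rho_d$ of the span of these
three functions and these polynomials. The functionals
$$
\ell_j=\int_0^{2\pi}\rho_j(s)(v(s)-s)\,ds
=-\int_0^{2\pi}\!\!\int_\theta^{u(\theta)}\rho_j(s)\,ds\,d\theta
$$
are affine in $v$ and of class $C^3$ in $\psi$, with
$d\ell_j(\psi)\chi=-\int\rho_j(u)\chi$. Put $p=d-3$ and
$\Pi=(\ell_4,\dots,\ell_d)$.

\begin{lemma}\label{lem:3.3}
Near the origin, the system
\begin{equation}\label{e:3.5}
F(\psi)+\sum_{j=1}^d\lambda_j\rho_j(u)=0,\qquad
(\ell_1,\dots,\ell_d)=(0,0,0,y)
\end{equation}
has a unique solution $(\psi_y,\lambda(y))\in H^2\times\R^d$, of class $C^2$
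in $y\in\R^p$. The function $g(y)=e(\psi_y)$ satisfies (b) and (c) of
Theorem~\ref{th:2.1}, where $v_y=(\id+\psi_y)^{-1}$. The derivative $T$ of
$y\mapsto\psi_y$ at $0$ maps $\ker d^2g(0)$ isomorphically onto a complement
of $\mathfrak m$ in $\ker L$, and
\begin{equation}\label{e:3.6}
d^3g(0)(y,y,y)=d^3e(0)(Ty,Ty,Ty)\qquad\forall\,y\in\ker d^2g(0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal X_0\subset H^2$ be the orthogonal space in $L^2$ of
$\rho_1,\rho_2,\rho_3$, and $\mathcal X_1\subset\mathcal X_0$ that of
$\rho_1,\dots,\rho_d$. The form $q$ is positive definite on $\mathcal X_1$.
The linearization of \eqref{e:3.5} in $(\psi,\lambda)$ is Fredholm of index
zero. If $(\chi,\lambda)$ is in its kernel, then $\chi\in\mathcal X_1$ and
$q(\chi)=0$, so $\chi=0$ and $\lambda=0$. Hence the implicit function
theorem applies. From \eqref{e:3.5} we get $dg=(\lambda_4,\dots,\lambda_d)$,
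so $g$ is $C^3$.

Since $de(0)=0$, we have $d^2g(0)(y,y)=q(Ty)$. Differentiating \eqref{e:3.5}
shows that $T$ is injective and that
$\mathcal X_0=T(\R^p)\oplus\mathcal X_1$ is a $q$-orthogonal sum. By
Lemma~\ref{lem:A.1}, $H^2=\mathcal X_0\oplus\mathfrak m$. Thus $d^2g(0)$ has
the index of $q$, and $T$ maps its kernel onto $\ker L\cap\mathcal X_0$.
Together with Lemma~\ref{lem:3.1} this proves (b).

If $\chi\in\ker L$ and $\psi(t)=t\chi+O(t^2)$, then $q(\psi(t))=O(t^4)$, and
so
\begin{equation}\label{e:3.7}
e(\psi(t))=e(0)+\tfrac16t^3\,d^3e(0)(\chi,\chi,\chi)+o(t^3).
\end{equation}
Taking $\psi(t)=\psi_{ty}$ gives \eqref{e:3.6}.

A minimal disc that is uniformly close to $X$ is $C^2$ close to $X$. So it
solves \eqref{e:3.5} with $\lambda=0$, and $dg(y)=0$. Conversely, let
$dg(y)=0$, so that $\lambda_j=0$ for $j\ge4$. By \eqref{e:3.1},
$u'F(\psi_y)$ is orthogonal to $\mathfrak m$. Hence
$\sum_{j\le3}\lambda_j\int\rho_j\,(m\circ v_y)=0$ for all
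$m\in\mathfrak m$. Lemma~\ref{lem:A.1} gives $\lambda=0$, that is,
$F(\psi_y)=0$. This proves (c).
\end{proof}

Choose a ball $D$ so small that $\sup|v_y-\id|\le\varepsilon$ for $y\in D$,
and put
$$
\mathcal N=\{v\in\M:\ \sup|v-\id|\le\varepsilon,\ \Pi(v)\in D\}.
$$
This is a neighborhood of $X$, since $\sup|v-\id|=\sup|u-\id|$. The fibres
of $\Pi$ in $\mathcal N$ are convex, and $E$ is convex on them by
Lemma~\ref{lem:3.2}. It remains to compare the smooth solution $v_y$ with
competitors that are merely monotone.

\begin{lemma}\label{lem:3.4}
If $v\in\mathcal N$ and $\Pi(v)=y$, then $E(v)\ge g(y)+\|v-v_y\|^2$.
\end{lemma}

\begin{proof}
For a periodic function $\varphi$ of bounded variation put
$$
\mathcal D(\varphi)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}
K(s+h,s)\,W'(\Delta_hv_y)\,\Delta_h\varphi\,ds\,dh .
$$
Let $\bar h={\rm dist}(h,2\pi\Z)$. Since $v_y$ is a $C^1$ diffeomorphism,
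$|W'(\Delta_hv_y)|\le C/\bar h$. Also
$\|\Delta_h\varphi\|_{L^1}\le\bar h\,{\rm Var}(\varphi)$. So the integral
converges absolutely, and $\mathcal D$ is continuous along $L^1$-convergent
sequences with uniformly bounded variation.

Let $\xi$ be a smooth periodic vector field with flow $\xi_t$. We
differentiate $E(\xi_t\circ v_y)$ at $t=0$ in two ways. By \eqref{e:3.4} the
result is $\mathcal D(\xi\circ v_y)$. The corresponding boundary map is
$\gamma\circ u\circ\xi_t^{-1}$ with $u=\id+\psi_y$, so the result is also
$-\int F(\psi_y)u'\xi$. By \eqref{e:3.5} this means that
\begin{equation}\label{e:3.8}
\mathcal D(\varphi)=\sum_{j=1}^d\lambda_j(y)\int_0^{2\pi}\rho_j\varphi
\end{equation}
for $\varphi=\xi\circ v_y$. By mollifying $\varphi\circ u$ we obtain
\eqref{e:3.8} for every $\varphi$ of bounded variation.

Now let $E(v)<\infty$ and $\varphi=v-v_y$. This function is orthogonal to
all $\rho_j$, so $\mathcal D(\varphi)=0$. On the other hand,
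$\mathcal D(\varphi)$ is the right derivative of $E(v_y+t\varphi)$ at $t=0$.
Indeed, where $K\ge0$ the difference quotients of the integrand in
\eqref{e:3.4} are monotone in $t$, and where $K<0$ they are bounded. The
assertion follows from Lemma~\ref{lem:3.2}.
\end{proof}

This completes the proof of Theorem~\ref{th:2.1}.

\begin{proof}[Proof of Corollary~\ref{cor:2.2}]
Let $a=E(X)$. By (a), the homotopy $(1-t)v+t\,v_{\Pi(v)}$ maps
$E^a\cap\mathcal N$ into itself. It retracts this set onto
$\{v_y:g(y)\le a\}$, which is homeomorphic to $\{g\le a\}$. The homotopy
preserves the fibres, and $X$ is the only point of $E^a$ in the fibre over
$0$. So it preserves the complement of $X$, and excision gives the first
assertion. The second follows from (b), (c) and the Gromoll--Meyer shifting
theorem in finite dimensions \cite[Ch.~I, \S5]{Ch}.
\end{proof}

\section{Proof of Theorem~\ref{th:2.3}}\label{sec:4}

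We keep the notation of Section~\ref{sec:3}. For the moment assume only (O1)
and that the branch points $z_1,\dots,z_b$ are simple. Expanding
$Z\cdot Z=0$ at $z_j$ gives $A_j\cdot A_j=A_j\cdot B_j=0$ and
\begin{equation}\label{e:4.1}
Z'\cdot Z'=(B_j\cdot B_j)(z-z_j)^2+\cdots .
\end{equation}
The isotropic vectors in the plane $A_j^\perp\subset\C^3$ are the multiples
of $A_j$. So (O2) means that $B_j\cdot B_j\ne0$ for all $j$.

Let $\mathfrak f$ be the space of real $\chi$ on $\partial\D$ for which
$\tau=iz\chi$ extends meromorphically to $\D$, with at most simple poles at
the $z_j$ and no other poles. These are the forced Jacobi fields of
\cite{BT}. The residues $a_j={\rm Res}_{z_j}\tau$ identify
$\mathfrak f/\mathfrak m$ with $\C^b$: prescribed residues are attained by
$\chi=2\,{\rm Re}\sum_ja_j/(iz(z-z_j))$. For $\chi\in\mathfrak f$ the
function $\tau Z$ is holomorphic and $\chi\gamma'=2\,{\rm Re}(\tau Z)$.
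Hence
\begin{equation}\label{e:4.2}
Z_\chi=(\tau Z)',\qquad Z\cdot Z_\chi=0,\qquad
Z_\chi(z_j)\in a_jB_j+\C A_j .
\end{equation}
In particular $\mathfrak f\subset\ker L$. By Lemma~\ref{lem:3.1}, equality
holds exactly when $\nu(X)=0$.

\begin{lemma}[Tromba]\label{lem:4.1}
For $\chi\in\mathfrak f$,
$$
d^3e(0)(\chi,\chi,\chi)=8\pi\,{\rm Re}\sum_j(B_j\cdot B_j)\,a_j^3 .
$$
\end{lemma}

\begin{proof}
Let $u_t$ be the flow of $\chi$. By \eqref{e:3.7} we have to compute the
third derivative $E'''$ of $E(u_t)$ at $t=0$. Write $X=2\,{\rm Re}\,\Xi$ with
$\Xi'=Z$, and put $\Xi_k=(\tau\partial_z)^k\Xi$. The $k$-th derivative of
$\gamma\circ u_t$ at $t=0$ is $\gamma_k=2\,{\rm Re}\,\Xi_k$. If
$\langle\cdot,\cdot\rangle$ denotes the Dirichlet product of harmonic
extensions, then
$$
E'''=\langle\gamma,\gamma_3\rangle+3\langle\gamma_1,\gamma_2\rangle .
$$
For $U$ holomorphic in $\D$ and any $V$ on $\partial\D$, Green's formula
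gives
$$
\langle2\,{\rm Re}\,U,2\,{\rm Re}\,V\rangle
=2\,{\rm Im}\oint(V+\overline V)\cdot dU .
$$
This applies to $U=\Xi$ and to $U=\Xi_1$. The form
$\omega(U,V)={\rm Im}\oint\overline V\cdot dU$ is symmetric and invariant
under reparametrization. Differentiating
$\omega(\Xi\circ u_t,\Xi\circ u_t)$ three times yields
$\omega(\Xi,\Xi_3)+3\omega(\Xi_1,\Xi_2)=0$. Also
$\oint\Xi_3\cdot d\Xi=\oint\Xi_1\cdot d\Xi_2=-\oint\Xi_2\cdot d\Xi_1$.
Therefore
$$
E'''=4\,{\rm Im}\oint\Xi_2\cdot d\Xi_1
=4\,{\rm Im}\oint\tau\,\Xi_1'\cdot\Xi_1'\,dz
=4\,{\rm Im}\oint\tau^3\,Z'\cdot Z'\,dz,
$$
where we used $Z\cdot Z=Z\cdot Z'=0$. The residue theorem and \eqref{e:4.1}
finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2.3}]
\noindent{\bf Step 1}. Let $X$ be ordinary, so that $\ker L=\mathfrak f$. By
Lemmas~\ref{lem:3.3} and~\ref{lem:4.1} there are linear coordinates
$y=(x,a)$, with $x=(x_+,x_-)$, $x_-\in\R^{i(X)}$ and $a\in\C^b$, in which
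$$
g=g(0)+g_0+g_1,\qquad g_0=|x_+|^2-|x_-|^2+{\rm Re}\sum_ja_j^3,
$$
and the remainder satisfies
$$
\nabla_xg_1=O(|x|^2+|a|^2),\qquad
\nabla_ag_1=O(|x|^2+|x||a|)+o(|a|^2).
$$
Consider a critical point of $g_0+sg_1$ near $0$, where $s\in[0,1]$. The
equation in $x$ gives $|x|\le C|a|^2$. The equation in $a$ then gives
$|a|^2=o(|a|^2)$. So $0$ is the only critical point in a neighborhood
independent of $s$. By Theorem~\ref{th:2.1}(c), $X$ is isolated.

Critical groups are constant along a $C^1$-continuous family of $C^2$
functions on $\R^p$ that have a unique critical point in a fixed
neighborhood \cite[Ch.~I, Th.~5.6]{Ch}. With Corollary~\ref{cor:2.2} we get
$C_*(X)\cong C_*(g_0,0)$.

\noindent{\bf Step 2}. For $\zeta\in\C$ put
$$
\zeta(t)=(1-t)\zeta+t\min\{{\rm Re}\,\zeta-|{\rm Im}\,\zeta|,\,0\},
\qquad t\in[0,1].
$$
The real part does not increase, and $\zeta(t)\ne0$ if $\zeta\ne0$ and
$t<1$. So this homotopy lifts through $\zeta=a^3$ to a deformation
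retraction of $\C$ onto the tripod $\Upsilon=\{a:a^3\le0\}$. Apply it to
every $a_j$, and contract $x_+$ linearly to $0$. This retracts
$\{g_0\le0\}$ onto $\R^{i(X)}\times\Upsilon^b$.

A point that reaches the origin has $x_-=0$ and
${\rm Re}\,a_j^3\ge|{\rm Im}\,a_j^3|$ for all $j$. Since $g_0\le0$ there, it
is the origin. Hence $C_*(g_0,0)$ is the local homology of
$\R^{i(X)}\times\Upsilon^b$ at $0$. The local homology of $\Upsilon$ at $0$
is $\Z^2$, in degree one. The K\"unneth formula gives the theorem.
\end{proof}

\section{Proof of Theorem~\ref{th:2.4}}\label{sec:5}

We return to the original $C^1$ parametrization $\gamma$. Fix $c>0$, and let
$\delta$ and $\overline\M$ be as in Lemma~\ref{lem:A.2}. Choose a smooth
periodic function $W_\delta$ with $0\le W_\delta\le W$ that equals $W$ on
$[\delta,2\pi-\delta]$. Write $K=K^+-K^-$, and put
$$
E_+(v)=\frac1{2\pi}\iint K^+W(\Delta_hv),\qquad
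E_-(v)=\frac1{2\pi}\iint K^-W_\delta(\Delta_hv).
$$
The functional $E_+$ is convex and lower semicontinuous on $\overline\M$,
and infinite off $\M$. The functional $E_-$ is bounded and has a Lipschitz
gradient on $L^2$.

Let $\widehat E=E_+-E_-$ on $\overline\M$, and $\widehat E=\infty$ elsewhere
in $L^2$. Then $\widehat E\ge E\ge0$ on $\overline\M$, and $\widehat E=E$ on
$E^c$. So $\{\widehat E\le a\}=E^a$ for $a\le c$. Moreover
$\widehat E+\frac C2\|v\|^2$ is convex for some $C>0$.

Put $\sigma_0=1/(2C)$. For $0<\sigma\le\sigma_0$ the function
$v\mapsto\widehat E(v)+\|v-w\|^2/2\sigma$ has a unique minimum point
$P_\sigma w$, which depends continuously on $(\sigma,w)$. Let
$P=P_{\sigma_0}$, and let $f(w)$ be the minimum value for $\sigma=\sigma_0$.
Then $f\in C^{1,1}(L^2)$ and $\nabla f(w)=(w-Pw)/\sigma_0$. After completing
the square, these are the standard properties of the Moreau envelope of a
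convex function \cite{Mo}.

We write $f^a=\{f\le a\}$. For $a\le c$ the map $P$ sends $f^a$ into the
compact set $E^a$. Hence $f$ satisfies the Palais--Smale condition below the
level $c$.

\begin{lemma}\label{lem:5.1}
A critical point $w$ of $f$ with $f(w)<c$ is a minimal disc, and
$f(w)=E(w)$.
\end{lemma}

\begin{proof}
We have $w=Pw$. So $w\in\M$, $f(w)=E(w)$, and
\begin{equation}\label{e:5.1}
\widehat E(v)\ge E(w)-\|v-w\|^2/2\sigma_0\qquad\forall\,v .
\end{equation}
Let $Y$ be the harmonic map belonging to $w$. Let $\xi_t$ be the flow of a
smooth vector field on $\overline\D$ that is tangent to $\partial\D$; we use
the same letter for the lift of its boundary values. By Lemma~\ref{lem:A.1}
and the implicit function theorem there is a smooth path
$\phi_t\in\mathcal G$ with $\phi_0=\id$ and
$v_t=\phi_t\circ\xi_t\circ w\in\M$. Then $\|v_t-w\|=O(t)$, and
$$
E(v_t)\le d(t):=\frac12\int_\D|\nabla(Y\circ\xi_t^{-1})|^2 .
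$$
The function $d$ is smooth and $d(0)=E(w)<c$. So $\widehat E(v_t)=E(v_t)$
for small $t$, and \eqref{e:5.1} gives $d'(0)=0$. A map that is stationary
for all such inner variations is conformal \cite[\S4.5]{DHS}.
\end{proof}

\begin{lemma}\label{lem:5.2}
For $a<c$ the inclusion $E^a\subset f^a$ is a homotopy equivalence with
inverse $P$. Let $X$ be a minimal disc with $E(X)=a$. Then
$C_*(X)\cong C_*(f,X)$ if $X$ is critical for $f$, and $C_*(X)=0$ otherwise.
\end{lemma}

\begin{proof}
On $E^a$ use the homotopy $P_{s\sigma_0}$, $s\in[0,1]$, with $P_0=\id$. It is
continuous at $s=0$ because $\|P_\sigma v-v\|^2\le2\sigma a$. On $f^a$ use
$w_s=(1-s)w+sPw$. Testing the minimum with $v=Pw$ gives
\begin{equation}\label{e:5.2}
f(w_s)\le f(w)-\bigl(1-(1-s)^2\bigr)\|w-Pw\|^2/2\sigma_0 .
\end{equation}
This proves the first assertion.

If $v\in E^a$ and $P_\sigma v=X$, then $a+\|X-v\|^2/2\sigma\le E(v)\le a$, so
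$v=X$. In the same way $w\in f^a$ and $Pw=X$ imply $w=X$. Thus $P$ and the
first homotopy preserve the complement of $X$. If $PX\ne X$, the first
homotopy deforms all of $E^a$ into $E^a\setminus\{X\}$, and $C_*(X)=0$.

If $PX=X$, then $f(X)=a$. By \eqref{e:5.2}, $w_s=X$ with $s>0$ and
$w\in f^a$ forces $w=Pw=X$. So both homotopies are homotopies of pairs, and
$C_*(X)\cong C_*(f,X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2.4}]
Take $c_0$ larger than the energies of all minimal discs. By
Lemma~\ref{lem:A.2}, $E_+$ is bounded on $E^{c_0}$. Since $E_+$ is convex
and $E\le E_+$, the convex hull of $E^{c_0}$ lies in $E^{c_1}$ for some
$c_1>c_0$. So the inclusion $E^{c_0}\subset E^{c_1}$ is null-homotopic.

Construct $f$ with $c>c_1$. By Lemma~\ref{lem:5.1}, $f$ has finitely many
critical points below $c$, and they all lie below $c_0$. Hence
$f^{c_0}\subset f^{c_1}$ is a homotopy equivalence. By Lemma~\ref{lem:5.2}
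it is also null-homotopic. Therefore $f^{c_0}$ is contractible.

Let $a\le c_0$ be a regular value, and let $\epsilon>0$ be small. The
inclusion $f^a\subset\{f<a+\epsilon\}$ is an isomorphism in homology. It is
homotopic to $P$, whose image is the compact set $E^a$ or a subset of it.
This set lies in a finite union of open balls contained in
$\{f<a+\epsilon\}$. Such a union has finitely generated homology, and
therefore so has $f^a$.

If $a$ is a critical value, $H_*(f^{a+\epsilon},f^{a-\epsilon})$ is the
direct sum of the critical groups of $f$ at that level
\cite[Ch.~I, \S4]{Ch}. So these groups are finitely generated. The Morse
relation for $f$ on $f^{c_0}$ (same reference) reads
$$
\sum_{w\ {\rm critical}}\ \sum_k{\rm rank}\,C_k(f,w)\,t^k
=\sum_k{\rm rank}\,H_k(f^{c_0})\,t^k+(1+t)Q(t).
$$
The first sum on the right equals $1$. Lemmas~\ref{lem:5.1}
and~\ref{lem:5.2} turn this identity into the assertion.
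\end{proof}

\section{Proofs of Theorem~\ref{th:2.5} and Corollary~\ref{cor:2.6}}\label{sec:6}

Let $\mathcal A$ be the set of $H^r$ embeddings of the circle in $\R^3$. We
need the following part of the index theorem.

\begin{theorem}[B\"ohme--Tromba \cite{BT}; see also \cite{DHT2}]\label{th:6.1}
Let $r$ be sufficiently large. For $\gamma$ in a residual subset of
$\mathcal A$, every minimal disc has no boundary branch point and only
simple interior branch points.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:2.5}(i)]
Take $r\ge7$ as in Theorem~\ref{th:6.1}, and fix $b\ge0$. It suffices to
find a residual set of curves for which every disc with (O1) and exactly $b$
branch points, all simple, is ordinary.

\noindent{\bf Step 1}. Let $\mathcal H$ be the Banach algebra of holomorphic
functions on $\D$ with boundary values in $H^1$. Take $\gamma\in\mathcal A$,
a diffeomorphism $u\in\mathcal P$ of class $H^2$ with $u'>0$, and distinct
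points $z_1,\dots,z_b\in\D$. Put $R=\prod(z-z_j)$, and divide with remainder:
$$
Z:=\partial_z\mathsf h[\gamma\circ u]=R\widetilde Z+S,\qquad\deg S<b .
$$
On the open set where $\widetilde Z$ has no zero in $\overline\D$, define
$$
\Psi(\gamma,u,z_1,\dots,z_b)=(S,\widetilde Z\cdot\widetilde Z)
\in\C^{3b}\times\mathcal H .
$$
This map is of class $C^4$, and its zeros are the discs under consideration.
At a zero, a variation satisfies
$\delta Z=\delta R\,\widetilde Z+R\,\delta\widetilde Z+\delta S$. Hence
\begin{equation}\label{e:6.1}
Z\cdot\delta Z=R^2\,\widetilde Z\cdot\delta\widetilde Z+Z\cdot\delta S .
\end{equation}
Moreover $\delta S=0$ if and only if $\delta Z(z_j)=-A_j\,\delta z_j$ for all
$j$.

\noindent{\bf Step 2}. We show that the partial derivative $\Psi'$ in
$(u,z_1,\dots,z_b)$ has real Fredholm index $3$ at every zero. The variation
$\delta u=u'\chi$ gives $\delta Z=Z_\chi$. The map
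$\Phi\mapsto{\rm Im}(z^2\Phi)$ from $\mathcal H$ to $H^1$ has index $-3$. By
\eqref{e:3.2} and Lemma~\ref{lem:3.1}, $\chi\mapsto Z\cdot Z_\chi$ therefore
has index $3$. Multiplication by $R^2$ has index $-4b$ on $\mathcal H$. By
\eqref{e:6.1}, $\chi\mapsto\widetilde Z\cdot\delta\widetilde Z$ has index
$3+4b$. The points $z_j$ add $2b$ real unknowns, and $S$ adds $6b$ real
equations. The total is $3$.

It follows that the full derivative of $\Psi$ has closed range. The range is
also dense. Indeed, variations of $\gamma$ give a dense set of
$\delta Z\in\mathcal H^3$, and
$\delta Z\mapsto(\delta S,\widetilde Z\cdot\delta\widetilde Z)$ is onto,
because the components of $\widetilde Z$ have no common zero in the maximal
ideal space $\overline\D$ of $\mathcal H$.

So $\Psi^{-1}(0)$ is a $C^4$ manifold, and its projection to $\mathcal A$ is
Fredholm of index $3$. By the Sard--Smale theorem \cite{Sm} the regular
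values form a residual set. Over a regular value $\Psi'$ is onto, and hence
$\dim\ker\Psi'=3$.

\noindent{\bf Step 3}. Consider a disc over a regular value. For
$\chi\in\ker L$ we have $Z\cdot Z_\chi=0$, so $Z_\chi(z_j)\in A_j^\perp$.
This defines a real linear map
$$
\beta:\ker L\longrightarrow\bigoplus_jA_j^\perp/\C A_j\cong\C^b .
$$
If $\beta(\chi)=0$, we can choose the $\delta z_j$ so that $\delta S=0$. By
\eqref{e:6.1} we then obtain an element of $\ker\Psi'$. Thus
$\dim\ker\beta\le3$, and $\ker\beta=\mathfrak m$ by \eqref{e:4.2}.

It follows that $\dim\ker L\le2b+3$, which is (O3) by Lemma~\ref{lem:3.1}.
It also follows that $\beta$ is injective on $\mathfrak f/\mathfrak m$. By
\eqref{e:4.2} this means $B_j\notin\C A_j$ for every $j$, which is (O2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2.5}(ii)]
The minimal discs have bounded energy, and uniform limits of minimal discs
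are minimal discs. By Lemma~\ref{lem:A.2} they form a compact subset of
$\M$. By Theorem~\ref{th:2.3} each of them is isolated, so they are finite
in number. Theorems~\ref{th:2.3} and~\ref{th:2.4} give \eqref{e:1.1}.
Finally, $m_k-m_{k-1}+\cdots+(-1)^km_0-(-1)^k$ is the coefficient of $t^k$
in $Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2.6}]
Part (i) is the inequality $m_1-m_0\ge-1$. For (ii), let $X$ be the given
disc, and put $k=i(X)+b(X)\ge1$. Suppose that there are at most two minimal
discs. A minimizer of $E$ exists and is a minimal disc. Being isolated, it
contributes exactly $1$ to the sum in Theorem~\ref{th:2.4}. So it differs
from $X$, and $1+2^{b(X)}t^k=1+(1+t)Q(t)$. This fails at $t=-1$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{th:2.4} and Lemmas~\ref{lem:3.2}--\ref{lem:3.4} do not use the
dimension of the ambient space, if the index and the nullity are taken to be
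those of $q$ modulo $\mathfrak m$. In particular, for nondegenerate immersed
discs in $\R^n$ the critical groups in the uniform topology are those
predicted by the Hessian.

We have not computed the critical groups at multiple branch points or at
boundary branch points. In the first case Corollary~\ref{cor:2.2} reduces
the question to finitely many variables, but the cubic term no longer
decides it. In the second case our proof of Lemma~\ref{lem:3.2} fails,
because $v$ is not Lipschitz. Theorem~\ref{th:2.4} covers both cases, and
neither occurs for generic curves.

\appendix
\section{The space $\M$ and the functional $E$}\label{app:A}

Let $\Sigma=\{\theta\in\R^3:\theta_1<\theta_2<\theta_3<\theta_1+2\pi\}$. For
a nondecreasing $v$ with $v(s+2\pi)=v(s)+2\pi$ put
$$
\alpha(v)=\Bigl(\int_0^{2\pi}\rho_jv\Bigr)_{j=1,2,3}.
$$
If $v$ is strictly increasing, then $\alpha(v)\in\Sigma$. Call $v$ a
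\emph{step} if it is constant on an open interval of length $2\pi$. For a
step, $\alpha(v)\notin\Sigma$. Indeed $\theta_3=\theta_1+2\pi$ if the jump
lies in $I_2$, and otherwise $\theta_1=\theta_2$ or $\theta_2=\theta_3$.

\begin{lemma}\label{lem:A.1}
For $v\in\mathcal P$ the linear map $m\mapsto(\int\rho_j\,(m\circ v))_j$ from
$\mathfrak m$ to $\R^3$ is invertible, and $\phi\mapsto\alpha(\phi\circ v)$
is a diffeomorphism from $\mathcal G$ onto $\Sigma$. Consequently $\M$ is
homeomorphic to $\mathcal P/\mathcal G$.
\end{lemma}

\begin{proof}
Suppose that the three integrals vanish and $m\ne0$. Since $v$ is strictly
increasing, $m\circ v$ takes both signs on each $I_j$. Then $m$ has three
zeros in one period, which is impossible. So
$\phi\mapsto\alpha(\phi\circ v)$ is a local diffeomorphism.

Let $\phi_n$ leave every compact subset of $\mathcal G$, with
$\alpha(\phi_n\circ v)$ bounded. A subsequence of $\phi_n$ converges to a
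step away from its jumps, and then $\phi_n\circ v$ converges almost
everywhere to a step. So the map is proper, and hence a covering of the
convex set $\Sigma$. Since $\mathcal G$ is connected, it is a
diffeomorphism. The element $\phi$ with $\phi\circ v\in\M$ depends
continuously on $v$, by the implicit function theorem.
\end{proof}

Let $\overline\M\subset L^2(0,2\pi)$ be the set of nondecreasing $v$ with
$v(s+2\pi)=v(s)+2\pi$ and $\alpha(v)=\alpha(\id)$. It is convex, it is
compact by Helly's theorem, and it contains no step. Extend $E$ by $+\infty$
to $\overline\M\setminus\M$. Choose $\eta\in(0,1)$ such that $K(s+h,s)>0$ for
$|h|\le\eta$.

\begin{lemma}\label{lem:A.2}
Let $\gamma$ be of class $C^1$.
\begin{enumerate}
\item[\bf (i)] Formula \eqref{e:3.4} holds for every $v\in\mathcal P$, and
the negative part of its integrand is bounded.
\item[\bf (ii)] For each $c$ the set $E^c$ is compact. There is $\delta>0$
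such that $\delta\le\Delta_hv\le2\pi-\delta$ for all $v\in E^c$ and
$h\in[\eta,2\pi-\eta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu_k=\int_0^{2\pi}\gamma'(s)e^{-ikv(s)}ds$. For $v\in\mathcal P$ and
$k\ne0$, the $k$-th Fourier coefficient of $\gamma\circ u$ is
$\mu_k/2\pi ik$. Hence
\begin{equation}\label{e:A.1}
E(v)=\frac1{2\pi}\sum_{k\ge1}\frac{|\mu_k|^2}k .
\end{equation}

{\bf (i)} For $\frac12\le\varrho<1$ let
$$
W^\varrho(a)=-\log\frac{|1-\varrho e^{ia}|}2
=\log2+\sum_{k\ge1}\frac{\varrho^k\cos ka}k .
$$
Since $\iint K=0$, we have
$\iint KW^\varrho(\Delta_hv)=\sum_{k\ge1}\varrho^k|\mu_k|^2/k$. Moreover
$0\le W^\varrho\le W+1$, and $W^\varrho\to W$ as $\varrho\to1$. Where $K<0$
we have $h\in[\eta,2\pi-\eta]$. There $\Delta_hv$ stays away from $0$ and
$2\pi$, because $v$ is strictly increasing. So the part with $K<0$ converges
boundedly. The part with $K\ge0$ converges by dominated convergence if its
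limit is finite, and by Fatou's lemma otherwise.

{\bf (ii)} Let $v\in\overline\M$ be constant on a maximal interval with
endpoints $s_1<s_2$. Then $s_2-s_1<2\pi$. The measure on the circle whose
Fourier transform is $(\mu_k)$ has the atom
$\gamma(s_2)-\gamma(s_1)\ne0$. By Wiener's theorem the Ces\`aro means of
$|\mu_k|^2$ have a positive limit, so the series in \eqref{e:A.1} diverges.
Thus \eqref{e:A.1} holds on all of $\overline\M$. By Fatou's lemma $E$ is
lower semicontinuous there, and $E^c$ is compact.

If $v_n\in E^c$ and $\Delta_\eta v_n(s_n)\to0$, a subsequence converges to an
element of $E^c$ that is constant on an interval. This is impossible. So
$\Delta_hv\ge\delta$ for $h\ge\eta$, and the upper bound follows by
periodicity.
\end{proof}

\end{document}
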